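# On the Gaussian Law for Waves in a Random Medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Schrödinger equation on $\mathbb Z^d$, $d\ge2$, with a time-independent Gaussian potential of small strength $\lambda$. The incident wave is a plane wave or a monochromatic beam. We prove that the scattered wave is asymptotically a circular Gaussian field as $\lambda\to0$. This holds at all kinetic times $t\sim\lambda^{-2}$, up to the diffusive times $\lambda^{-2-\kappa}$, and for time-harmonic waves with absorption down to $\lambda^{2+\kappa}$. It establishes the Gaussian conjecture of speckle theory for a static medium that scatters in all directions. As an application, a plane wave turns into Berry's random wave, and its intensity obeys the Rayleigh law.

## 1. Introduction

This paper deals with a basic hypothesis of the statistical theory of waves. After multiple scattering in a weakly disordered medium, a coherent wave is expected to become a circular Gaussian field, so that its intensity is exponentially distributed [Go, Sh]. This is known as the Gaussian conjecture. We prove it for beams in the Anderson model.

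The result is simplest for a plane wave:
$$i\partial_t\psi=H\psi,\qquad H=H_0+\lambda V,\qquad \psi(0,x)=e^{ik\cdot x},\quad x\in\mathbb Z^d. \tag{1.1}$$
Here $H_0$ is the nearest neighbour hopping, with symbol $\varepsilon$, and the $V(x)$ are independent standard normal variables. Let $E=\varepsilon(k)$, and let $m$ be the diagonal entry of the free resolvent at $E+i0$. We show that, in the sense of finite-dimensional distributions,
$$\psi(t,x)\approx e^{ik\cdot x-it(E-\lambda^2m)}+\big(1-e^{-2\lambda^2t\,{\rm Im}\,m}\big)^{1/2}g_E(x) \tag{1.2}$$
for $\lambda^{-2+\kappa}\le t\le\lambda^{-2-\kappa}$. The field $g_E$ is Berry's random wave [Be], the circular Gaussian field whose spectral measure is the normalized Liouville measure on $\{\varepsilon=E\}$.

Our starting point is an idea of Dudnikova, Komech and Spohn [DKS], who treat a homogeneous medium with random initial data. They read the Kirchhoff formula as a normalized sum of many weakly dependent terms and prove a central limit theorem for it. In a random medium the corresponding formula is a sum over the last scattering event. For $u=\lambda^2(H-z)^{-1}e^{ik\cdot x}$ and $M=(H_0-z-\lambda^2m)^{-1}$,
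$$u(x)=\lambda^2Me^{ik\cdot x}-\sum_aM_{xa}\big(\lambda V(a)+\lambda^2m\big)u(a). \tag{1.3}$$
The weights $\lambda^2|M_{xa}|^2$ have total mass of order one and extend to the distance $\lambda^{-2}$. We prove a central limit theorem for (1.3) in three steps, modelled on those of [DKS].

**I.** The fourth moments of $u$ are bounded, up to a small power of $\lambda^{-1}$.

**II.** The correlation functions of $u$ are given by an explicit formula, up to a small error.

**III.** The characteristic functional of $u$ is close to a Gaussian one.

**Remarks.** i) Bernstein's blocks, used in [DKS], are not available here. Each $u(a)$ depends on the potential throughout the region of summation. We use Gaussian integration by parts instead, as in Stein's method [Ch, NP].

ii) The main new tool is Lemma 5.1. Distinct translates of the energy surface have little overlap. Therefore an average against the product of two resolvents suppresses all but the slowest oscillations of the intensity, although the resolvents are themselves random. This closes the inequality for the fourth moments, and it makes the variance produced by the integration by parts nearly deterministic.

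iii) We do not treat point sources, eigenfunctions or non-Gaussian potentials. The exponent $\kappa$ is small.

Section 2 states the main theorem and reduces it to three propositions. Section 3 applies it to plane waves. Section 4 contains the resolvent bounds, and Sections 5–7 carry out Steps I–III. Section 8 relates the infinite lattice to a periodic model. Appendix A concerns the energy surface.

For static potentials, earlier results describe averages of quadratic expressions in the wave. The linear Boltzmann equation was derived in [Sp, EY], its self-averaging in [C], and diffusion at times $\lambda^{-2-\kappa}$ in [ESY]. The work closest to ours in technique is that of Black, Drogin and Hernández [BDH], who prove diffusion for $d\ge2$ without diagrams. The method of Section 4, which combines matrix concentration, $\ell^4$ bounds and a self-consistent equation, is taken from them.

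Gaussian limits are known when the medium is renewed along the evolution. This covers time-dependent potentials [BKR, GK] and paraxial models, which have no backscattering [GS, BN1, BN2]. Convergence of Lagrangian states to Berry's wave on negatively curved manifolds is proved in [IR, IV], where the mechanism is classical chaos. We know of no earlier proof of the Gaussian law in the multiple scattering regime of a static medium without the paraxial approximation, even at kinetic times.

## 2. Main results

### 2.1. Notations

Let $(H_0f)(x)=\sum_{|y-x|=1}f(y)$, $\varepsilon(k)=2\sum_j\cos k_j$ and $e_q(x)=e^{iq\cdot x}$. We write $dk$ for the normalized Haar measure on $\mathbb T^d$, and $|p|$ for the distance from $p\in\mathbb T^d$ to $0$. The norm in $\ell^s$ is $\|\cdot\|_s$, and that of a random variable is $\|\cdot\|_{L^s}$.

Let $\rho_x(e)\,de$ be the image of $e^{ik\cdot x}dk$ under $\varepsilon$. The density $\rho_x$ is smooth away from the critical values of $\varepsilon$. The free resolvent has the kernel $R_\zeta(x)=\int\rho_x(e)(e-\zeta)^{-1}de$. For a noncritical $E\in(-2d,2d)$ and a fixed $x$,
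$$R_\zeta(x)=R_{E\pm i0}(x)+O(|\zeta-E|),\qquad\pm{\rm Im}\,\zeta>0,\quad \zeta\to E. \tag{2.1}$$
Put $m=R_{E+i0}(0)$ and $B_E(x)=\rho_x(E)/\rho_0(E)$. Then ${\rm Im}\,m=\pi\rho_0(E)>0$ and
$$R_{E+i0}(x)-R_{E-i0}(x)=2i\,({\rm Im}\,m)\,B_E(x). \tag{2.2}$$

### 2.2. Random solutions

Define $\psi_q(t,x)=(e^{-itH}e_q)(x)$ by the Dyson series in powers of $H_0$.

**Proposition 2.1.** *i) The term of order $j$ is a sum over walks of length $j$ starting at $x$. It involves $V$ only on these walks, and it is bounded by $(2d|t|)^j/j!$.*

*ii) $\mathbb E|\psi_q(t,x)|^2=1$ and $\|e^{-iq\cdot x}\psi_q(t,x)-e^{-iq'\cdot x}\psi_{q'}(t,x)\|_{L^2}\le C|t|\,|q-q'|$.*

*Proof.* Part i) holds because the factors $e^{-is\lambda V(y)}$ have modulus one. The field $f_q=e_{-q}\psi_q$ is stationary in $x$ and solves $i\partial_tf_q=(H_0^q+\lambda V)f_q$, where $H_0^q$ has the symbol $\varepsilon(\cdot+q)$. This operator is symmetric for the scalar product $\mathbb E\overline{f(0)}g(0)$ on stationary fields, and $\|H_0^q-H_0^{q'}\|\le C|q-q'|$. Differentiating the norms of $f_q$ and $f_q-f_{q'}$ gives ii). ∎

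For ${\rm Im}\,z>0$ we set $(H-z)^{-1}e_q=i\int_0^\infty e^{izt}\psi_q(t)\,dt$. Both definitions extend linearly to superpositions of plane waves.

### 2.3. Main theorem

We impose the following conditions.

**S0.** The $V(x)$ are independent standard normal variables.

**S1.** $d\ge2$, $0<|E|<2d$, and $E$ is not a critical value of $\varepsilon$.

**S2.** The incident wave is $\varphi=\int e_q\,\nu(dq)$. The complex measure $\nu$ has total variation at most $\lambda^{-d\kappa}$ and is supported in $\{|\varepsilon(q)-E|\le\lambda^{2-\kappa}\}$.

**S3.** The field $\psi$ is either
$$e^{-itH}\varphi\ \text{ with }\ \lambda^{-2+\kappa}\le t\le\lambda^{-2-\kappa},\qquad\text{or}\qquad\lambda^2(H-E-i\eta)^{-1}\varphi\ \text{ with }\ \lambda^{2+\kappa}\le\eta\le\lambda^{2-\kappa}.$$

For a finitely supported $\Psi:\mathbb Z^d\to\mathbb C$ put $Z=\sum_x\Psi(x)\big(\psi(x)-\mathbb E\psi(x)\big)$.

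**Theorem 2.2.** *There is $\kappa=\kappa(d,E)>0$ such that, under S0–S3 and for small $\lambda$,*
$$\Big|\mathbb E\exp\{i\,{\rm Re}\,Z\}-\exp\{-\tfrac14\mathbb E|Z|^2\}\Big|\le C\lambda^\kappa. \tag{2.3}$$
*The constant $C$ depends only on $d$, $E$ and $\Psi$.*

The second exponential is the characteristic functional of the circular Gaussian field with the covariance of $\psi$. A translation of $\varphi$ changes only the phase of $\nu$, so (2.3) is uniform in the place of observation.

**Examples.** Condition S2 holds for a plane wave with $\varepsilon(k)=E$. It holds for a beam $a(\lambda^2x)e^{ik\cdot x}$ with $\hat a\in L^1$ of compact support, and for a finite sum of such beams with different directions. The factor $\lambda^{-d\kappa}$ leaves room to rescale a beam that has been diluted by diffusion.

### 2.4. The periodic model

Fix a small $\alpha>0$ and put
$$\Delta=\lambda^{2-\alpha},\qquad L=\lceil\lambda^{-2-10\alpha}\rceil,\qquad\mathcal Z=\{z:\ |{\rm Re}\,z-E|\le\Delta,\ \ \lambda^{2+\alpha}\le|{\rm Im}\,z|\le\Delta\}.$$
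Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $n=L^d$, and let $\Lambda^*\subset\mathbb T^d$ be the dual lattice. Brackets $\langle\cdot\rangle$ denote the average over $\Lambda$ or $\Lambda^*$. We identify $\Lambda$ with a cube centred at $0$ and use the same potential there.

We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le C\lambda^{-K\alpha}b$ for small $\lambda$. Here **$K$ depends only on $d$**, while $C$ may depend on $\alpha$, $E$ and $\Psi$. The positive exponents $\theta,\beta,c$ below depend only on $d$ and $E$. The number $\alpha$ is chosen after them.

On $\Lambda$, for $z\in\mathcal Z$, let
$$G=(H-z)^{-1},\qquad M=(H_0-z-\lambda^2m_z)^{-1},$$
where $m_z=m$ if ${\rm Im}\,z>0$ and $m_z=\bar m$ otherwise. Both matrices are symmetric. A *wave* is a field
$$u=u_{z,q}=\lambda^2G(z)e_q,\qquad z\in\mathcal Z,\quad q\in\Lambda^*.$$
Its conjugate $u_{\bar z,-q}$ is again a wave. Primes refer to a second wave $u'=u_{z',q'}$.

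The pair $(V(\cdot+a),u(\cdot+a))$ has the law of $(V,e^{iq\cdot a}u)$. We call this *stationarity*. It allows us to replace spatial averages of absolute moments by their values at one site. For instance, $\langle|u|^2\rangle\prec1$ for every $V$, and hence $\mathbb E|u(x)|^2\prec1$.

The next three propositions hold for small $\alpha$, uniformly in the parameters of the waves. The sites $x,y$ range over a fixed finite set.

**Proposition 2.3.** $\mathbb E|u(x)|^4\prec1$.

**Proposition 2.4.** *We have $\mathbb Eu(x)=\lambda^2(Me_q)(x)+O_\prec(\lambda^c)$ and*
$$\mathbb E\big[(u(x)-\mathbb Eu(x))(u'(y)-\mathbb Eu'(y))\big]=S(x,y)+O_\prec(\lambda^c), \tag{2.4}$$
*where*
$$S(x,y)=\lambda^2\sum_aM_{xa}\,\mathbb E[u(a)u'(a)]\,M'_{ay}.$$
*If $z$ and $z'$ lie in the upper half-plane, then $S(x,y)\prec\lambda^c$.*

**Proposition 2.5.** *Let $X=\int(u_{z,q}(x)-\mathbb Eu_{z,q}(x))\,\mu(dx,dz,dq)$ be real, where $\mu$ is a nonrandom complex measure of total variation $\prec1$. Then $\mathbb Ee^{iX}-e^{-\mathbb EX^2/2}\prec\lambda^c$.*

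To return to $\mathbb Z^d$, let $q_L$ be a point of $\Lambda^*$ nearest to $q$. Let $\mathcal C$ be the segment from $E-\Delta+i\lambda^{2+\alpha}$ to $E+\Delta+i\lambda^{2+\alpha}$.

**Lemma 2.6.** *i) For $z\in\mathcal Z$ with ${\rm Im}\,z>0$, the field $\lambda^2(H-z)^{-1}e_q$ on $\mathbb Z^d$ differs from $u_{z,q_L}$ at $x$ by at most $C\lambda^{\alpha/3}$ in $L^2$.*

*ii) If $|\varepsilon(q)-E|\le\lambda^{2-\alpha/2}$ and $\lambda^{-2+\alpha/2}\le t\le\lambda^{-2-\alpha}$, then*
$$\Big\|\psi_q(t,x)-\frac1{2\pi i\lambda^2}\int_{\mathcal C}e^{-itz}u_{z,q_L}(x)\,dz\Big\|_{L^2}\le C\lambda^{\alpha/3}. \tag{2.5}$$

**Proof of Theorem 2.2.** Choose $\alpha$ so small that all the bounds $\prec\lambda^c$ in use imply the bound $C\lambda^\alpha$. Put $\kappa=\alpha/(20d)$.

By Lemma 2.6, $Z$ is within $C\lambda^{\alpha/3-d\kappa}$ in $L^2$ of a superposition $\tilde Z$ of centred waves. These waves have ${\rm Im}\,z>0$, and the total variation of the superposition is $\prec1$. Since $\|Z\|_{L^2}\le C\lambda^{-(d+1)\kappa}$, replacing $Z$ by $\tilde Z$ changes both terms of (2.3) by $O(\lambda^\kappa)$.

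Proposition 2.5 applies to $X={\rm Re}\,\tilde Z$. Finally, $\mathbb EX^2=\frac12\mathbb E|\tilde Z|^2+\frac12{\rm Re}\,\mathbb E\tilde Z^2$, and $\mathbb E\tilde Z^2\prec\lambda^c$ by Proposition 2.4. ∎

## 3. Application to plane waves

For a plane wave the Gaussian field can be identified completely.

**Theorem 3.1.** *Let S0 and S1 hold, $\varepsilon(k)=E$, and $\lambda^{-2+\kappa}\le t\le\lambda^{-2-\kappa}$. Then $\psi=\psi_k(t,\cdot)$ satisfies (2.3), and for fixed $x,y$*
$$\mathbb E\psi(x)=e^{ik\cdot x-it(E-\lambda^2m)}+O(\lambda^\kappa), \tag{3.1}$$
$$\mathbb E\psi(x)\overline{\psi(y)}-\mathbb E\psi(x)\,\mathbb E\overline{\psi(y)}=\big(1-e^{-2\lambda^2t\,{\rm Im}\,m}\big)B_E(x-y)+O(\lambda^\kappa). \tag{3.2}$$

*Proof.* Replace $\psi$ by the integral in (2.5), and put $q=k_L$. By Proposition 2.4, the mean of this integral is $f(\varepsilon(q)-\lambda^2m)e_q(x)+O_\prec(\lambda^c)$, with $f$ defined in (8.1) below. Formula (8.2) and the bound $t|q-k|\le C\lambda^{9\alpha}$ give (3.1).

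For (3.2), apply (2.4) to $u=u_{z,q}$ and $u'=\overline{u_{z_1,q}}$ with $z,z_1\in\mathcal C$. By stationarity, $A=\mathbb E[u(a)u'(a)]\prec1$ does not depend on $a$. Let $\zeta=z+\lambda^2m$ and $\zeta'=\bar z_1+\lambda^2\bar m$. Then $M-M'=(\zeta-\zeta')MM'$ and $|\zeta-\zeta'|\ge2\lambda^2{\rm Im}\,m$. By (2.1), (2.2) and (4.1) below,
$$S(x,y)=\frac{2iA\lambda^2\,{\rm Im}\,m}{\zeta-\zeta'}\,B_E(x-y)+O_\prec(\lambda^2).$$
Integrate in $z$ and $z_1$. The covariance of $\psi$ is then a constant multiple of $B_E(x-y)$, up to $O(\lambda^\kappa)$. To find the constant, put $x=y$ and use (3.1) and $\mathbb E|\psi(x)|^2=1$. ∎

**Corollary 3.2.** *Let $\lambda\to0$ and $\lambda^2t\to\infty$ with $t\le\lambda^{-2-\kappa}$. Then the finite-dimensional distributions of $\psi_k(t,\cdot)$ converge to those of the centred circular Gaussian field with covariance $B_E(x-y)$. In particular,*
$$\mathbb P\big(|\psi_k(t,0)|^2>s\big)\to e^{-s},\qquad s\ge0. \tag{3.3}$$

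For fixed $\lambda$ and $t$, the intensity is a stationary function of independent variables, so it is ergodic. The probability in (3.3) is therefore, almost surely, the density of the sites $x$ with $|\psi_k(t,x)|^2>s$. Thus the Rayleigh law is observed in a single sample of the medium.

## 4. Bounds for the resolvent

In Sections 4–7 all operators act on $\ell^2(\Lambda)$. We use two standard facts.

First, suppose a function on $\mathbb T^d$ is analytic and polynomially bounded in $\lambda^{-1}$ in a strip of width ${\rm const}\cdot\lambda^{2+\alpha}$. By Poisson summation, its average over $\Lambda^*$ differs from its integral by $O(\lambda^\infty)$. In particular, for bounded $x-y$ and $|{\rm Im}\,\zeta|\ge\lambda^{2+\alpha}$,
$$(H_0-\zeta)^{-1}_{xy}=R_\zeta(x-y)+O(\lambda^\infty). \tag{4.1}$$

Second, we use the Gaussian Poincaré inequality [Pi]: for smooth $F$ and $s\ge2$,
$$\|F-\mathbb EF\|_{L^s}\le C_s\Big\|\Big(\sum_a|\partial_aF|^2\Big)^{1/2}\Big\|_{L^s},\qquad\partial_a=\frac{\partial}{\partial V(a)}. \tag{4.2}$$
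The derivatives we need are
$$\partial_aG_{xy}=-\lambda G_{xa}G_{ay},\qquad\partial_au(x)=-\lambda G_{xa}u(a). \tag{4.3}$$

Put $z_0=E+i\Delta$ and
$$r(k)=|\varepsilon(k)-z_0|^{-1},\qquad Q=|H_0-z_0|^{-1/2},\qquad J(p)=\langle r(\cdot)\,r(\cdot+p)\rangle.$$
The matrix $Q$ is real and symmetric, and $\|Q\|^2\le\Delta^{-1}$. The following lemma is proved in Appendix A.

**Lemma 4.1.** *We have $\|Q\delta_x\|_2^2=\langle r\rangle\le C|\log\lambda|$. There is $\theta\in(0,1)$ such that*
$$\lambda^2J(p)\prec\min\{1,(\lambda^2/|p|)^\theta\},\qquad p\in\Lambda^*.$$

From now on, $\beta=\theta/4$ and $c=\theta\beta/(2d)$.

**Lemma 4.2.** $\|Qf\|_4\prec\lambda^{(\beta-1)/2}\|f\|_2$.

*Proof.* We use the classical $L^4$ argument, cf. [Co]. Let $\|f\|_2=1$ and $g=Qf$, and let tildes denote the unitary Fourier transform. Then
$$\|g\|_4^4=\frac1n\sum_p\Big|\sum_k\tilde g(k+p)\overline{\tilde g(k)}\Big|^2.$$
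Each term is at most $\|g\|_2^4\le\lambda^{-4}$. The points with $|p|\le\lambda^{3/2}$ form a fraction $O(\lambda^{3d/2})$ of $\Lambda^*$, so they contribute $O(\lambda^{-1})$.

For the other $p$, the Cauchy–Schwarz inequality bounds the term by $nJ(p)\sum_k|\tilde f(k+p)|^2|\tilde f(k)|^2$. Their total contribution is at most $\max_{|p|>\lambda^{3/2}}J(p)\prec\lambda^{-2+\theta/2}$. ∎

Call an operator *admissible* if it has the form $A=QBQ$ with $\|B\|\prec1$. By Lemmas 4.1 and 4.2, such an operator satisfies
$$\|A\|\prec\lambda^{-2},\quad\|A\delta_x\|_2\prec\lambda^{-1},\quad\|Af\|_4\prec\lambda^{(\beta-3)/2}\|f\|_2,\quad\|A\delta_x\|_4\prec\lambda^{(\beta-1)/2}. \tag{4.4}$$
Comparing symbols, we see that $(H_0-\zeta)^{-1}$ is admissible if $\zeta-E\prec\lambda^2$ and $|{\rm Im}\,\zeta|\ge\lambda^{2+\alpha}$. In particular, $M$ is admissible.

**Lemma 4.3.** *Outside an event of probability $O(\lambda^\infty)$, all the operators $G(z)$, $z\in\mathcal Z$, are admissible.*

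*Proof.* For real symmetric $n\times n$ matrices $A_a$ and $\sigma^2=\|\sum A_a^2\|$, one has [Tr]
$$\mathbb P\Big(\Big\|\sum V(a)A_a\Big\|\ge s\Big)\le2n\,e^{-s^2/2\sigma^2}.$$
For $\lambda QVQ$ the parameter is $\sigma^2=\lambda^2\langle r\rangle\|Q\|^2\le C\lambda^\alpha|\log\lambda|$. Hence $\|\lambda QVQ\|\le1/2$ outside an event of probability $O(\lambda^\infty)$.

The operator $U=Q(H_0-z_0)Q$ is unitary. Therefore
$$G_0:=G(z_0)=QB_0Q,\qquad B_0=(U+\lambda QVQ)^{-1},\qquad\|B_0\|\le2. \tag{4.5}$$
For $z\in\mathcal Z$,
$$G(z)=G_0+(z-z_0)G_0^2+(z-z_0)^2G_0G(z)G_0.$$
Since $|z-z_0|\le3\Delta$ and $\|G(z)\|\le\lambda^{-2-\alpha}$, this gives $G(z)=QBQ$ with $\|B\|\le C\lambda^{-2\alpha}$. ∎

For every $V$, the quantities estimated in Sections 4–7 are bounded by a fixed power of $\lambda^{-1}$. The exceptional event thus contributes $O(\lambda^\infty)$ to each expectation, and we omit it.

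**Lemma 4.4.** *Let $\xi(a)=G_{aa}-m_z$. Then $\|\max_a|\xi(a)|\|_{L^2}\prec\lambda^\beta$. For every nonrandom $f$,*
$$\Big\|\sum_af(a)(G-M)_{ay}\Big\|_{L^2}\prec\lambda^{\beta-1}\|f\|_2. \tag{4.6}$$

*Proof.* By conjugation we may assume ${\rm Im}\,z>0$. Let $g=\mathbb EG_{00}$. Then ${\rm Im}\,g>0$, and $g\prec1$ by admissibility.

By (4.3) and (4.4), the gradient of $G_{aa}$ has length $\lambda\|G\delta_a\|_4^2\prec\lambda^\beta$. Apply (4.2) with $s$ so large that $n^{1/s}\le\lambda^{-\alpha}$. This gives
$$\big\|\max_a|G_{aa}-g|\big\|_{L^2}\prec\lambda^\beta. \tag{4.7}$$

Let $\mathcal G$ be the diagonal part of $G$. Gaussian integration by parts in $(H_0-z)G=1-\lambda VG$ yields
$$(H_0-z)\,\mathbb EG=1+\lambda^2\,\mathbb E[\mathcal GG]. \tag{4.8}$$
The operator $\tilde M=(H_0-z-\lambda^2g)^{-1}$ is admissible, and (4.8) reads
$$\mathbb EG=\tilde M+\lambda^2\tilde M\,\mathbb E[(\mathcal G-g)G].$$
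Take the entry $(0,0)$. By (4.4) and (4.7), $g-\tilde M_{00}\prec\lambda^2\cdot\lambda^{-1}\lambda^\beta\lambda^{-1}=\lambda^\beta$. Also $\tilde M_{00}-m\prec\lambda^2$, by (2.1) and (4.1). Together with (4.7), this proves the bound for $\xi$.

Now (4.8) also reads $\mathbb EG-M=\lambda^2M\,\mathbb E[\xi G]$. Hence $\|(\mathbb EG-M)\delta_y\|_2\prec\lambda^{\beta-1}$. The gradient of $\sum_af(a)G_{ay}$ has length at most $\lambda\|Gf\|_4\|G\delta_y\|_4\prec\lambda^{\beta-1}\|f\|_2$. These two bounds and (4.2) give (4.6). ∎

## 5. The fourth order moments

We regard a function $h$ on $\Lambda$ also as a multiplication operator, and put $\hat h(p)=\langle e_{-p}h\rangle$.

**Lemma 5.1.** *Let $h=uu'$ be the product of two waves. Let each of $A,A'$ be one of the operators $G(\cdot)$, $M(\cdot)$, at any point of $\mathcal Z$. Then*
$$\mathbb E\big|\lambda^2\big(A(h-\mathbb Eh)A'\big)_{xy}\big|^2\prec\lambda^{2c}\big(1+\mathbb E|h(0)|^2\big). \tag{5.1}$$

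*Proof. Step 1.* We begin with a deterministic inequality. Write $A=QBQ$ and $A'=QB'Q$. For any function $f$,
$$|(AfA')_{x,x+w}|\le\|Q\delta_x\|_2\,\|B\|\,\|QfQB'Q\delta_{x+w}\|_2.$$
Square and sum over $x$. In the Fourier basis one finds $\|QfQ\|_{HS}^2=n\sum_pJ(p)|\hat f(p)|^2$. Hence
$$\frac1n\sum_x\big|\lambda^2(AfA')_{x,x+w}\big|^2\prec\sum_p\lambda^2J(p)\,|\hat f(p)|^2. \tag{5.2}$$
No independence between $f$ and $A,A'$ is required here.

Take $f=h-\mathbb Eh$ and $w=y-x$. By stationarity, the expectation of the left side of (5.2) equals the left side of (5.1).

*Step 2.* Put $b=\beta/d$. If $|p|>\lambda^{2-b}$, Lemma 4.1 gives $\lambda^2J(p)\prec\lambda^{\theta b}=\lambda^{2c}$. By Parseval's identity, the expected contribution of these $p$ is $\prec\lambda^{2c}\,\mathbb E|h(0)|^2$.

*Step 3.* The number of the remaining $p$ is at most $C(L\lambda^{2-b})^d\prec\lambda^{-\beta}$, and $\lambda^2J(p)\prec1$ for each of them. By (4.3),
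$$\partial_a\hat h(p)=-\frac\lambda n\Big[u(a)\big(G(e_{-p}u')\big)(a)+u'(a)\big(G'(e_{-p}u)\big)(a)\Big].$$
We have $\|u'\|_2\prec\sqrt n$, so (4.4) gives
$$\|u\|_4\prec\lambda^{(\beta+1)/2}\sqrt n,\qquad\|G(e_{-p}u')\|_4\prec\lambda^{(\beta-3)/2}\sqrt n.$$
The same bounds hold with the two waves exchanged. Thus the gradient of $\hat h(p)$ has length $\prec\lambda^\beta$, and $\mathbb E|\hat f(p)|^2\prec\lambda^{2\beta}$ by (4.2). The expected contribution of the remaining $p$ is therefore $\prec\lambda^\beta\le\lambda^{2c}$. ∎

**Proof of Proposition 2.3.** Let $h=u\bar u$. By (4.2) and (4.3),
$$\mathbb E|u(0)-\mathbb Eu(0)|^4\le C\,\mathbb E\Big(\lambda^2\sum_a|G_{0a}|^2h(a)\Big)^2=C\,\mathbb E\big|\lambda^2\big(G(z)\,h\,G(\bar z)\big)_{00}\big|^2.$$
Split $h=\mathbb Eh+(h-\mathbb Eh)$. The function $\mathbb Eh$ is a constant $\prec1$, and $\lambda^2\|G\delta_0\|_2^2\prec1$. Lemma 5.1 bounds the contribution of the second part. Since also $\mathbb Eu(0)\prec1$, we obtain
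$$\mathbb E|u(0)|^4\le C\lambda^{-K\alpha}\big(1+\lambda^{2c}\,\mathbb E|u(0)|^4\big).$$
The left side is finite. If $K\alpha<c$, then for small $\lambda$ the last term can be absorbed into it. ∎

## 6. Convergence of correlation functions

For two waves define
$$\Gamma(x,y)=\lambda^2\sum_aM_{xa}\,u(a)u'(a)\,G'_{ay}.$$

**Lemma 6.1.** $\|\Gamma(x,y)-S(x,y)\|_{L^2}\prec\lambda^c$.

*Proof.* Let $h=uu'$. Then
$$\Gamma(x,y)-S(x,y)=\lambda^2\big(M(h-\mathbb Eh)G'\big)_{xy}+\lambda^2\sum_af(a)(G'-M')_{ay},$$
where $f(a)=M_{xa}\mathbb Eh(a)$. The first term has $L^2$ norm $\prec\lambda^c$, by Lemma 5.1 and Proposition 2.3. In the second term $f$ is nonrandom and $\|f\|_2\prec\lambda^{-1}$. Its $L^2$ norm is therefore $\prec\lambda^\beta$, by (4.6). ∎

**Lemma 6.2.** *We have $\mathbb Eu(x)=\lambda^2(Me_q)(x)+O_\prec(\lambda^\beta)$. There is a random field $v$ with $\|v(x)\|_{L^2}\prec\lambda^\beta$ such that*
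$$\mathbb E\big[(u(x)-\mathbb Eu(x))F\big]=-\lambda\sum_aM_{xa}\,\mathbb E[u(a)\,\partial_aF]+\mathbb E[v(x)F] \tag{6.1}$$
*for every smooth bounded $F(V)$ with bounded gradient.*

*Proof.* Rewrite (1.3) as
$$u=\lambda^2Me_q-\lambda M(V+\lambda\mathcal G)u+\lambda^2M(\xi u). \tag{6.2}$$
Since $\partial_au(a)=-\lambda G_{aa}u(a)$, integration by parts gives
$$\mathbb E\big[(V(a)+\lambda G_{aa})u(a)F\big]=\mathbb E[u(a)\,\partial_aF].$$
In particular, the middle term of (6.2) has mean zero.

The last term satisfies $\langle|\lambda^2M(\xi u)|^2\rangle\prec\max|\xi|^2$. By Lemma 4.4 and stationarity, its $L^2$ norm at each site is $\prec\lambda^\beta$. Both assertions follow, with $v=\lambda^2M(\xi u-\mathbb E[\xi u])$. ∎

**Proof of Proposition 2.4.** The formula for the mean is part of Lemma 6.2. Take $F=u'(y)-\mathbb Eu'(y)$ in (6.1). By (4.3), the right side equals $\mathbb E\Gamma(x,y)+O_\prec(\lambda^\beta)$. Lemma 6.1 then gives (2.4).

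Now let $z,z'$ lie in the upper half-plane. Put $\zeta=z+\lambda^2m$, $\zeta'=z'+\lambda^2m$ and $p=q+q'$. By stationarity, $\mathbb E[u(a)u'(a)]$ equals $e^{ip\cdot a}$ times a constant $\prec1$. Hence $S(x,y)\prec\lambda^2|I|$, where
$$I=\Big\langle\frac{e^{ik\cdot(x-y)}}{(\varepsilon(k+p)-\zeta)(\varepsilon(k)-\zeta')}\Big\rangle_{k\in\Lambda^*}.$$
Fix a small $p_0>0$, independent of $\lambda$. If $|p|\ge p_0$, then $\lambda^2I\prec\lambda^2J(p)\prec\lambda^{2\theta}$.

If $|p|<p_0$, replace the average by an integral. Put
$$\varepsilon_s=s\,\varepsilon(\cdot+p)+(1-s)\varepsilon,\qquad\zeta_s=s\zeta+(1-s)\zeta'.$$
Both $\zeta$ and $\zeta'$ lie in the upper half-plane, so Feynman's formula applies:
$$I=\int_0^1ds\int\frac{e^{ik\cdot(x-y)}\,dk}{(\varepsilon_s(k)-\zeta_s)^2}+O(\lambda^\infty).$$
For small $p_0$, the gradient of $\varepsilon_s$ is uniformly bounded below near the level $E$. The image of $e^{ik\cdot(x-y)}dk$ under $\varepsilon_s$ then has a density that is uniformly smooth near $E$. The inner integral is the derivative of its Cauchy transform at $\zeta_s$, and so it is bounded. Thus $\lambda^2I=O(\lambda^2)$. ∎

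## 7. Convergence of characteristic functionals

**Proof of Proposition 2.5.** Let $\Gamma_X$ and $S_X$ be the integrals of $\Gamma(x,y)$ and $S(x,y)$ against $\mu\otimes\mu$. Let $v_X$ be the integral of $v(x)$ against $\mu$. Lemmas 6.1 and 6.2 give
$$\|\Gamma_X-S_X\|_{L^2}+\|v_X\|_{L^2}\prec\lambda^c.$$
By (2.4), $\sigma^2:=\mathbb EX^2=S_X+O_\prec(\lambda^c)$.

Apply (6.1) with $F=e^{isX}$, $0\le s\le1$, and integrate against $\mu$. By (4.3),
$$\mathbb E[Xe^{isX}]=is\,\mathbb E[\Gamma_Xe^{isX}]+\mathbb E[v_Xe^{isX}].$$
Hence $\chi(s)=\mathbb Ee^{isX}$ satisfies
$$\chi'(s)=-s\sigma^2\chi(s)+O_\prec(\lambda^c),\qquad\chi(0)=1.$$
Since $\sigma^2\ge0$, integration gives $\chi(1)=e^{-\sigma^2/2}+O_\prec(\lambda^c)$. ∎

## 8. Passage to the infinite lattice

**Proof of Lemma 2.6.** *Step 1.* By Proposition 2.1 ii), replacing $q$ by $q_L$ changes $\psi_q(t,x)$ by at most $C(1+t)/L$ in $L^2$. It therefore changes $\lambda^2((H-z)^{-1}e_q)(x)$ by at most $C\lambda^2({\rm Im}\,z)^{-2}/L$. Both errors are $O(\lambda^{8\alpha})$.

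For $q\in\Lambda^*$, the walks of length less than $L/4$ contribute equally on $\mathbb Z^d$ and on $\Lambda$. By Proposition 2.1 i), the two evolutions at $x$ agree up to $O(\lambda^\infty)$ for $t\le\lambda^{-2-2\alpha}$. Later times contribute $O(\lambda^\infty)$ in $L^2$ to the resolvent, because ${\rm Im}\,z\ge\lambda^{2+\alpha}$.

This proves i). It also reduces ii) to the torus, with $q\in\Lambda^*$ and $|\varepsilon(q)-E|\le2\lambda^{2-\alpha/2}$.

*Step 2.* The approximation in (2.5) is $f(H)e_q$, where
$$f(s)=\frac1{2\pi i}\int_{\mathcal C}\frac{e^{-itz}}{s-z}\,dz. \tag{8.1}$$
We have $|e^{-itz}|\le e$ on $\mathcal C$, so $|f(s)|\le C|\log\lambda|$ for real $s$.

If ${\rm Im}\,s\le0$, the integral over the whole line containing $\mathcal C$ equals $e^{-its}$. If also $|s-E|\le\Delta/2$, one integration by parts bounds the two omitted half-lines by $C/(t\Delta)$. Thus
$$f(s)=e^{-its}+O(\lambda^{\alpha/2}),\qquad{\rm Im}\,s\le0,\quad|s-E|\le\Delta/2. \tag{8.2}$$

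*Step 3.* Let $P$ be the spectral projection of $H$ on $\{|s-E|>\Delta/2\}$. On this set $|s-z_0|\le3|s-E|$. On the event where (4.5) holds, it follows that
$$\|Pe_q\|_2\le3\|G_0(H-E)e_q\|_2\le3\,\frac{|\varepsilon(q)-E|}{\Delta}\sqrt n+6\lambda\Delta^{-1/2}\|QVe_q\|_2.$$
On the complementary event we use $\|Pe_q\|_2\le\sqrt n$. Since $\mathbb E\|QVe_q\|_2^2=n\langle r\rangle$, we get
$$\mathbb E\langle|Pe_q|^2\rangle\le C\lambda^\alpha|\log\lambda|.$$
Combining this with Step 2 and the spectral theorem gives
$$\mathbb E\big\langle|(e^{-itH}-f(H))e_q|^2\big\rangle\le C\lambda^\alpha|\log\lambda|^3.$$
Now (2.5) follows by stationarity. ∎

## Appendix A. Translates of the energy surface

Let $\mathcal I$ be a compact interval with $E$ in its interior, containing neither $0$ nor a critical value of $\varepsilon$. Let $\sigma_e$ be the surface measure on $\Sigma_e=\{\varepsilon=e\}$.

**Lemma A.1.** *There are $C$ and $\theta\in(0,1)$ such that $\sigma_e\{|g|\le s\}\le Cs^\theta$ for all $e\in\mathcal I$, $s>0$, and all*
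$$g(k)=\sum_j(a_j\cos k_j+b_j\sin k_j),\qquad\sum_j(a_j^2+b_j^2)=1.$$

*Proof. Step 1.* We show that $g$ cannot vanish on a nonempty open set $\mathcal O\subset\Sigma_e$. Suppose it does.

The function $\varepsilon$ is not constant on any open part of a hyperplane $k_j={\rm const}$. We may therefore shrink $\mathcal O$ so that all $\sin k_j\ne0$ on it. The vector $\nabla g$ is parallel to $\nabla\varepsilon$ on $\mathcal O$, so $b_j\cot k_j-a_j$ does not depend on $j$.

Fix $i\ne j$ and choose a point of $\mathcal O$ where $\gamma=\cos k_i+\cos k_j\ne0$. For $d=2$ this holds everywhere, since $\gamma=e/2$. For $d\ge3$ it can be arranged by varying the other coordinates. Now move along $\mathcal O$, changing only $k_i$ and $k_j$. With $\tau=\cos k_i$ in an interval, and with fixed signs,
$$\pm\frac{b_i\,\tau}{\sqrt{1-\tau^2}}\pm\frac{b_j(\gamma-\tau)}{\sqrt{1-(\gamma-\tau)^2}}=a_i-a_j.$$
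Continue this identity analytically in $\tau$. Each of the sets $\{\pm1\}$ and $\{\gamma\pm1\}$ contains a point that is not in the other. At such a point one term is bounded, so the coefficient of the other must vanish. Hence $b_i=b_j=0$ and $a_i=a_j$.

Thus $g=a_1\varepsilon/2$, and $g=a_1e/2\ne0$ on $\Sigma_e$. This is a contradiction.

*Step 2.* Near any point of $\varepsilon^{-1}(\mathcal I)$, choose analytic coordinates, one of which is $\varepsilon$. By Step 1, some directional derivative of $g$ in the remaining coordinates, of some order $l\ge0$, is nonzero at this point. It stays bounded below for nearby points and nearby coefficients.

If $l=0$, the sublevel set is locally empty for small $s$. Otherwise we use the estimate $|\{|F|\le s\}|\le C_ls^{1/l}$, which holds on an interval where $|F^{(l)}|\ge1$ [CCW]. Fubini's theorem and a finite covering of the compact set of points and coefficients complete the proof. ∎

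**Proof of Lemma 4.1.** The function $r$ changes by a bounded factor on cubes of side $2\pi/L\ll\Delta$. Averages over $\Lambda^*$ are therefore bounded by constant multiples of the corresponding integrals. Moreover,
$$r\le C\sum_ss^{-1}\mathbf 1\{|\varepsilon-E|\le s\},$$
where $s$ runs over the $O(|\log\lambda|)$ numbers $2^j\Delta$, $j\ge0$, not exceeding $8d$. Each set on the right has measure $O(s)$. Hence $\langle r\rangle\le C|\log\lambda|$ and $J(p)\le\langle r\rangle/\Delta\prec\lambda^{-2}$.

Now let $p\ne0$ and $s\le s'$. The function $\varepsilon(\cdot+p)-\varepsilon$ has the form considered in Lemma A.1, with a coefficient vector of length comparable to $|p|$. That lemma and the coarea formula give
$$\big|\{|\varepsilon-E|\le s,\ |\varepsilon(\cdot+p)-E|\le s'\}\big|\le Cs\,(s'/|p|)^\theta,$$
provided $[E-s,E+s]\subset\mathcal I$. For larger $s$ the bound is trivial. The case $s'\le s$ is symmetric. Summing over $s$ and $s'$, we obtain
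$$J(p)\le C|\log\lambda|\,\Delta^{\theta-1}|p|^{-\theta}\prec\lambda^{-2}(\lambda^2/|p|)^\theta.$$
This proves the lemma. ∎
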